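\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hd}{\hat d}
\newcommand{\dist}{{\rm dist}}
\newcommand{\diam}{{\rm diam}\,}
\newcommand{\tr}{{\rm tr}\,}

\title[Entropy expansiveness]{Entropy expansiveness for geodesic flows without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the geodesic flow of every closed Riemannian manifold without conjugate points is entropy expansive. In fact, the geodesics of the universal cover that stay at a bounded distance from a given one carry no entropy.

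When the fundamental group is acylindrically hyperbolic, we deduce that the flow satisfies Katok's intermediate entropy conjecture. For these groups we also prove that the flow is transitive. Nothing is assumed about the curvature, the Green bundles or the divergence of geodesic rays.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\pi$ be a semiconjugacy from a map $F$ onto a map $f$, both continuous on compact metric spaces. A theorem of Ledrappier and Walters \cite{LW} gives, for each $F$-invariant probability $\lambda$,
\begin{equation}\label{eq:LW}
h_{\pi_*\lambda}(f)\le h_\lambda(F)\le h_{\pi_*\lambda}(f)+\sup_x h_{top}(F,\pi^{-1}(x)).
\end{equation}
Sambarino and V\'asquez \cite{SV} (see also \cite{BFSV}) built on this inequality a method for systems that are hyperbolic only above a certain scale. One collapses the orbits that cannot be told apart at that scale, obtains an expansive model with specification, and checks that the collapsed classes have zero entropy. This is their condition (H1). It allows one to lift measures from the model without changing their entropy. If moreover almost every class is a point, their condition (H3), the measure of maximal entropy is unique.

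Geodesic flows without conjugate points are a natural field for this method, as Gelfert and Ruggiero showed for surfaces \cite{GR}. There a class consists of geodesics that stay at a bounded distance from each other in the universal cover. The question is whether such a family can carry entropy. For small distances, this asks whether the flow is \emph{entropy expansive} in the sense of Bowen \cite{Bo}.

Knieper \cite{Kn98} proved entropy expansiveness in nonpositive curvature. Liu and Wang \cite{LiuW} proved it for manifolds without focal points or with bounded asymptote, and for surfaces (see also \cite{GKOS}). These results rest on a uniform control of the distance between geodesics, or on the order of geodesics in a plane. Neither is available in general, and even the flat strip theorem fails \cite{Bu}. Yomdin's theory only shows that the entropy of a class is small when the distance is small \cite{Buz}. To our knowledge the question has remained open in every dimension greater than two. The works on measures of maximal entropy in those dimensions \cite{CKW,MR,Kn25} place additional hypotheses on the nontrivial classes.

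Here we answer the question in full: the classes have zero entropy, at every scale, on every closed manifold without conjugate points. The reason is the following. Along a geodesic that is typical for some invariant measure, the index form on $[0,T]$ degenerates at most subexponentially, whatever the Lyapunov exponents are. Two points are joined by only one geodesic, so knowing the endpoints with precision $e^{-o(T)}$ is enough to locate the whole segment. A class therefore has room for only $e^{o(T)}$ distinguishable typical segments.

Our first application concerns Katok's conjecture that a smooth system has ergodic measures of all entropies below the topological entropy. The usual approaches go through hyperbolic measures \cite{Ka}, a homogeneous structure \cite{GSW}, or a form of specification at all scales \cite{Sun}. None of these is known to be present for a general metric without conjugate points. Using the method of \cite{SV} with full shifts as models, we prove the conjecture whenever the fundamental group is acylindrically hyperbolic. This covers all hyperbolic groups and most three-manifold groups.

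Under the same hypothesis we prove that the flow is transitive. This was known for rank one manifolds of nonpositive curvature, by Ballmann \cite{Ba}, and under the uniform visibility axiom, by Eberlein \cite{Eb}. Visibility requires a hyperbolic fundamental group and also the divergence of geodesic rays, which is not known to hold in general in higher dimensions (see \cite[Section 2.1]{CKW}). Our hypothesis involves only the topology of the manifold.

Several ingredients come from earlier work. The comparison of Jacobi determinants with Green's solution of the Riccati equation \cite{Gr} is due to Freire and Ma\~n\'e \cite{FM}. The last step of Section~\ref{sec:proof1} is Misiurewicz's proof of the variational principle, in conditional form (compare \cite{LW,DS}). Lemma~\ref{le:bottleneck} is a version of Sisto's argument that acylindricity forces the Morse property \cite{Si}. Lemma~\ref{le:alphabet} is modelled on Yang's free semigroups of large growth \cite{Ya}. Averaging the derivative of a distance function along typical orbits, as we do in Section~\ref{sec:proof3}, is an idea used by Burago and Ivanov on tori \cite{BI}.

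\section{Statements}\label{sec:statements}

Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension $m\ge2$ without conjugate points. We denote by $X$ its universal cover and by $\Gamma$ the deck group. Two points $x,y\in X$ are joined by a unique geodesic $[x,y]$. It is minimizing and depends smoothly on $x$ and $y$.

We write $\phi_t$ for the geodesic flow on the unit tangent bundles $SM$ and $SX$, $\dist$ for the Sasaki distance, and $\gamma_v$ for the geodesic with initial vector $v$. For $v\in SX$ and $R>0$, the \emph{class of $v$ at scale $R$} is the compact set
$$[v]_R:=\{w\in SX\::\:d(\gamma_v(t),\gamma_w(t))\le R\ \text{ for all } t\ge0\}.$$
For a compact set $K$, $h_{top}(\phi_1,K)$ is Bowen's entropy, defined by counting $(n,\epsilon)$-separated subsets of $K$. A compact subset of $SX$ has the same entropy as its projection to $SM$, because the covering is a local isometry and $\phi_1$ is uniformly continuous. The flow is \emph{entropy expansive} if there is $\rho>0$ such that, for every $v\in SM$, the set
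$$\{w\in SM\::\:\dist(\phi_nv,\phi_nw)\le\rho\ \text{ for all integers } n\ge0\}$$
has zero entropy. For small $\rho$ this set lifts into a class at scale $1$.

Fix $o\in X$ and a bounded Borel fundamental domain $\cD\ni o$, and put $|g|=d(o,go)$ for $g\in\Gamma$. For $v\in SM$ let $\tilde v$ be its lift with footpoint in $\cD$, and define $\kappa_T(v)\in\Gamma$ by
$$\gamma_{\tilde v}(T)\in\kappa_T(v)\cD.$$
The function $\kappa_T$ takes finitely many values. We denote by $H_\nu(\kappa_T)$ its Shannon entropy with respect to a probability $\nu$.

\begin{maintheorem}\label{teo:classes}
For every $v\in SX$ and every $R>0$,
$$h_{top}(\phi_1,[v]_R)=0.$$
In particular, the geodesic flow of $M$ is entropy expansive. Moreover, every $\phi_1$-invariant probability $\nu$ on $SM$ satisfies
\begin{equation}\label{eq:formula}
h_\nu(\phi_1)=\lim_{n\to\infty}\frac1nH_\nu(\kappa_n).
\end{equation}
\end{maintheorem}

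Formula \eqref{eq:formula} says that all the entropy of a measure is visible in the fundamental group. It refines the equality of Freire and Ma\~n\'e \cite{FM},
\begin{equation}\label{eq:FM}
h_{top}(\phi_1)=\lim_{T\to\infty}\frac1T\log\#\{g\in\Gamma\::\:|g|\le T\}.
\end{equation}

An isometric action of $\Gamma$ on a space $Y$ is \emph{acylindrical} if for each $\epsilon>0$ there are $\varrho(\epsilon)$ and $N_0(\epsilon)$ with the following property: given two points at distance at least $\varrho(\epsilon)$, at most $N_0(\epsilon)$ elements move both of them by at most $\epsilon$. The group is \emph{acylindrically hyperbolic} if it is not virtually cyclic and acts acylindrically, with unbounded orbits, on a Gromov hyperbolic geodesic space. Such an action has infinitely many loxodromic elements whose pairs of fixed points at infinity are pairwise disjoint \cite[Theorem 1.1]{Os}.

\begin{maintheorem}\label{teo:katok}
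If $\Gamma$ is acylindrically hyperbolic, then for every $a\in[0,h_{top}(\phi_1)]$ the geodesic flow has an ergodic invariant probability $\nu$ with $h_\nu(\phi_1)=a$.
\end{maintheorem}

\begin{maintheorem}\label{teo:transitive}
If $\Gamma$ is acylindrically hyperbolic, then the geodesic flow has a dense orbit in $SM$.
\end{maintheorem}

\noindent{\bf Remark.} Theorem~\ref{teo:classes} is condition (H1) of \cite{SV} for geodesic flows. We do not prove (H3), so we make no unconditional claim about the uniqueness of the measure of maximal entropy (see Corollary~\ref{cor:factor}). Nor do we prove topological mixing in Theorem~\ref{teo:transitive}.

\section{Proof of Theorem~\ref{teo:classes}}\label{sec:proof1}

Along a unit speed geodesic $\gamma$ we write the Jacobi equation as $J''+\cR J=0$, and the index form as
$$I(V)=\int |V'|^2-\langle\cR V,V\rangle\,dt.$$
For $v\in SM$ and $t>0$ define a symmetric operator $U_t(v)$ on $v^\perp$ by $U_t(v)e=J'(0)$, where $J$ is the Jacobi field along $\gamma_v$ with $J(-t)=0$ and $J(0)=e$. By the index lemma, $\langle U_t(v)e,e\rangle$ is the minimum of $I$ over the piecewise $C^1$ normal fields on $[-t,0]$ with these boundary values. Extending fields by zero, we see that $U_t(v)$ is nonincreasing in $t$.

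Since $I$ is positive on nonzero fields vanishing at both ends, we have $U_t(v)+U_s(-v)>0$. Hence $-U_1(-v)\le U_t(v)\le U_1(v)$ for $t\ge1$. So there is $k_0$ with $\|U_t(v)\|\le k_0$ for all $v$ and all $t\ge1$, and the limit $U_\infty=\lim_{t\to\infty}U_t$ exists. The Borel functions
$$f_L:=\tr(U_L-U_\infty),\qquad L\ge1,$$
take values in $[0,2mk_0]$ and decrease pointwise to zero as $L\to\infty$. We call a vector $v\in SM$, and its lifts, \emph{tempered} if
$$\lim_{L\to\infty}\limsup_{T\to\infty}\frac1T\int_0^Tf_L(\phi_tv)\,dt=0.$$

\begin{lema}\label{le:tempered}
The tempered vectors have full measure for every $\phi_1$-invariant probability $\nu$.
\end{lema}

\begin{proof}
By Birkhoff's theorem, the time averages of $f_L$ converge almost everywhere to a function $f_L^*\ge0$ whose integral is $\iint_0^1f_L\circ\phi_t\,dt\,d\nu$. These integrals tend to zero by dominated convergence. Since $f_L^*$ is nonincreasing in $L$, it tends to zero almost everywhere.
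\end{proof}

For a field $V$ along a segment we put $\|V\|=\max_t|V(t)|$.

\begin{lema}\label{le:index}
Let $v$ be tempered and $\delta>0$. For all large $T$, every smooth field $V$ along $\gamma_v|[0,T]$ with $V(0)=V(T)=0$ satisfies
$$I(V)\ge e^{-\delta T}\|V\|^2.$$
\end{lema}

\begin{proof}
We work in a parallel orthonormal frame of $\dot\gamma_v^\perp$. Let $A_s$ be the matrix solution of the Jacobi equation with $A_s(s)=0$ and $A_s'(s)={\rm Id}$. For $t>s$ we have $\det A_s(t)>0$ and $A_s'(t)A_s(t)^{-1}=U_{t-s}(\phi_tv)$.

Put $a=-1$ and $b=T+1$. For $t\in[0,T]$ let
$$Q(t)=U_{t-a}(\phi_tv)+U_{b-t}(-\phi_tv),$$
so that $0<Q(t)\le2k_0$. Let $B$ be the matrix solution with $B(t)={\rm Id}$ and $B(b)=0$. Then $B'(t)=-U_{b-t}(-\phi_tv)$. The solution $A_a(\cdot)-B(\cdot)A_a(t)$ vanishes at $t$ and has derivative $Q(t)A_a(t)$ there, so it equals $A_t(\cdot)Q(t)A_a(t)$. Evaluating at $b$ gives
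\begin{equation}\label{eq:product}
A_a(b)=A_t(b)\,Q(t)\,A_a(t).
\end{equation}

Let $\Lambda(s,s')=\int_s^{s'}\tr U_\infty(\phi_rv)\,dr$. For $a\le s$ and $s+1\le s'\le b$, Liouville's formula gives
$$\log\det A_s(s')-\Lambda(s,s')=\log\det A_s(s+1)-\Lambda(s,s+1)+\int_{s+1}^{s'}f_{r-s}(\phi_rv)\,dr.$$
The first two terms on the right are uniformly bounded, since $SM$ is compact. In the integral, $f_{r-s}\le f_L$ as soon as $r\ge s+L$. Hence, with $C$ depending only on $M$,
$$|\log\det A_s(s')-\Lambda(s,s')|\le CL+\int_0^Tf_L(\phi_rv)\,dr\qquad\text{for all }L\ge1.$$
As $v$ is tempered, we can fix $L$ so that the right side is at most $\delta T/4$ for large $T$. Now take determinants in \eqref{eq:product}. The terms $\Lambda$ cancel, and we get $\det Q(t)\ge e^{-3\delta T/4}$. Since $Q(t)\le 2k_0$, for large $T$ all eigenvalues of $Q(t)$ are at least $e^{-\delta T}$, for every $t\in[0,T]$.

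Write $V=V^\perp+z\dot\gamma_v$ and extend $V^\perp$ by zero to $[a,b]$. The index lemma on $[a,t]$ and on $[t,b]$ gives
$$I(V)=I(V^\perp)+\int_0^Tz'^2\,dr\ge\langle Q(t)V^\perp(t),V^\perp(t)\rangle+\frac{z(t)^2}{T}\ge e^{-\delta T}|V(t)|^2$$
for every $t\in[0,T]$.
\end{proof}

\begin{lema}\label{le:stable}
Let $v\in SX$ be tempered and $\delta>0$. The following holds for all large $T$. If $c:[0,T]\to X$ is a geodesic, of any constant speed, with
$$d(c(0),\gamma_v(0))\le e^{-3\delta T}\quad\text{and}\quad d(c(T),\gamma_v(T))\le e^{-3\delta T},$$
then $d(c(t),\gamma_v(t))<e^{-\delta T}$ for all $t\in[0,T]$.
\end{lema}

\begin{proof}
Write $c(t)=\exp_{\gamma_v(t)}V(t)$. On a unit interval $[s,s+1]\subset[0,T]$, the field $V$ is a smooth function of the time, of $\phi_sv$, and of the boundary values $V(s),V(s+1)$. It vanishes when the boundary values do, and its linearization with respect to them is a Jacobi field. By Taylor's formula and the compactness of $M$,
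$$\|V''+\cR V\|\le C\|V\|^2\qquad\text{whenever }\|V\|\le1,$$
with $C$ depending only on $M$.

Assume $\|V\|\le1$ and put $\eta=e^{-3\delta T}$. Write $V=V_0+V_1$, where $V_1''=0$ and $V_0$ vanishes at $0$ and $T$. Then $\|V_1\|\le\eta$ and, enlarging $C$, we have $\|V_0''+\cR V_0\|\le C(\|V\|^2+\eta)$. Lemma~\ref{le:index} with $\delta/2$ and an integration by parts give
$$e^{-\delta T/2}\|V_0\|^2\le I(V_0)\le CT(\|V\|^2+\eta)\|V_0\|.$$
Therefore
$$\|V\|\le\eta+CTe^{\delta T/2}(\|V\|^2+\eta).$$
For large $T$ this inequality excludes the value $\|V\|=e^{-\delta T}$.

The allowed pairs of endpoints form a product of two balls, which is connected. Since there are no conjugate points, $\|V\|$ is a continuous function of this pair, and it vanishes at the center. So it is always less than $e^{-\delta T}$.
\end{proof}

For a partition $\cP$ of $SM$ we write $\cP^n=\bigvee_{j=0}^{n-1}\phi_{-j}\cP$.

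\begin{lema}\label{le:conditional}
Let $\nu$ be a $\phi_1$-invariant probability and $\cP$ a finite Borel partition with $\nu(\partial\cP)=0$. Then $H_\nu(\cP^n\,|\,\kappa_n)=o(n)$.
\end{lema}

\begin{proof}
Fix $\delta>0$ and cut $\cD$ into at most $Ce^{3m\delta n}$ Borel cells of diameter at most $e^{-3\delta n}$. Let $\mathcal E_n$ be the partition of $SM$ that records $\kappa_n(v)$, the cell of $\gamma_{\tilde v}(0)$, and the cell of $\kappa_n(v)^{-1}\gamma_{\tilde v}(n)$. Then
$$H_\nu(\mathcal E_n\,|\,\kappa_n)\le6m\delta n+2\log C.$$

Choose a point in each atom of $\mathcal E_n$, and let $v_n$ be the point chosen in the atom of $v$. A unit vector depends continuously on the endpoints of the unit segment that it generates. So Lemmas~\ref{le:tempered} and~\ref{le:stable} give
$$r_n(v):=\max_{0\le j<n}\dist(\phi_jv,\phi_jv_n)\longrightarrow0\qquad\text{for $\nu$-almost every }v.$$
For any $r>0$ and $j<n$, the probability that $\phi_jv$ and $\phi_jv_n$ lie in different atoms of $\cP$ is at most
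$$\nu(r_n>r)+\nu(\{w:\dist(w,\partial\cP)\le r\}).$$
It therefore tends to zero as $n\to\infty$, uniformly in $j$. The atom of $\phi_jv_n$ is determined by $\mathcal E_n$, so Fano's inequality gives $\max_{j<n}H_\nu(\phi_{-j}\cP\,|\,\mathcal E_n)\to0$. Thus $H_\nu(\cP^n\,|\,\kappa_n)\le6m\delta n+o(n)$, and $\delta$ is arbitrary.
\end{proof}

\begin{cor}
Formula \eqref{eq:formula} holds.
\end{cor}

\begin{proof}
We have $\kappa_n(v)=\kappa_1(v)\kappa_1(\phi_1v)\cdots\kappa_1(\phi_{n-1}v)$, and so
$$\limsup_{n\to\infty}\frac1nH_\nu(\kappa_n)\le h_\nu(\phi_1).$$
Lemma~\ref{le:conditional} gives $h_\nu(\phi_1,\cP)\le\liminf\frac1nH_\nu(\kappa_n)$ whenever $\nu(\partial\cP)=0$. Now let the diameter of $\cP$ tend to zero.
\end{proof}

It remains to pass from measures to individual classes. Let $\Omega_R\subset SM\times SM$ be the projection of $\{(v,w):w\in[v]_R\}$. It is compact and forward invariant under $\Phi=\phi_1\times\phi_1$. There is a finite set $S\subset\Gamma$ such that
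\begin{equation}\label{eq:bounded}
\kappa_q(w)\in S\,\kappa_q(v)\,S\qquad\text{for all }(v,w)\in\Omega_R\text{ and }q\ge1.
\end{equation}

Suppose that some class at scale $R$ has entropy greater than $a>0$. Then there are $v\in SM$, $\epsilon>0$ and, for infinitely many $n$, an $(n,\epsilon)$-separated set $K_n\subset SM$ with $\#K_n\ge e^{an}$ and $\{v\}\times K_n\subset\Omega_R$. Let $\sigma_n$ be the uniform measure on $\{v\}\times K_n$, and let $\lambda_n=\frac1n\sum_{j<n}\Phi^j_*\sigma_n$. Along a subsequence, $\lambda_n$ converges to a $\Phi$-invariant probability $\lambda$ on $\Omega_R$. Call $\nu$ its first marginal.

Let $\cP$ be any finite partition of diameter less than $\epsilon$ whose boundary is null for both marginals. Denote by $\cP_1,\cP_2$ its pullbacks by the two projections. Then $H_{\sigma_n}(\cP_2^n\,|\,\cP_1^n)=\log\#K_n$. Fix $q\ge1$. For each residue modulo $q$, cut $\{0,\dots,n-1\}$ into blocks of length $q$ that start at this residue, leaving out at most $2q$ indices. Summing over the residues, and using that conditional entropy is subadditive and is concave in the measure, we get
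\begin{align*}
q\log\#K_n&\le\sum_{j<n}H_{\Phi^j_*\sigma_n}(\cP_2^q\,|\,\cP_1^q)+2q^2\log\#\cP\\
&\le nH_{\lambda_n}(\cP_2^q\,|\,\cP_1^q)+2q^2\log\#\cP.
\end{align*}
Dividing by $n$ and passing to the limit, we obtain
$$H_\lambda(\cP_1^q\vee\cP_2^q)\ge H_\nu(\cP^q)+aq.$$
On the other hand, \eqref{eq:bounded} and Lemma~\ref{le:conditional}, applied to both marginals, give
$$H_\lambda(\cP_1^q\vee\cP_2^q)\le H_\nu(\kappa_q)+2\log\#S+o(q)=q\,h_\nu(\phi_1)+o(q).$$
Hence $h_\nu(\phi_1,\cP)+a\le h_\nu(\phi_1)<\infty$ for partitions of arbitrarily small diameter. This is a contradiction, and Theorem~\ref{teo:classes} is proved.

\section{Proof of Theorem~\ref{teo:katok}}\label{sec:proof2}

We first find in $\Gamma$ large alphabets whose words are followed by geodesics. Then we lift Bernoulli measures from the corresponding full shifts.

\subsection{Chains in the fundamental group}\label{sec:chains}

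Fix an action on a hyperbolic space $Y$ as in Section~\ref{sec:statements}, and a point $y_0\in Y$. On $\Gamma$ we consider the left invariant pseudometrics
$$d(g,g')=d(go,g'o)\qquad\text{and}\qquad\hd(g,g')=d_Y(gy_0,g'y_0).$$
The first is bi-Lipschitz equivalent to a word metric, so after rescaling $Y$ we have $\hd\le d$. Gromov products always refer to $\hd$:
$$(x|z)_w=\tfrac12\big(\hd(x,w)+\hd(z,w)-\hd(x,z)\big).$$
There is $\delta_0$ such that, for all $x,y,z,w\in\Gamma$,
\begin{equation}\label{eq:hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta_0.
\end{equation}

Take three loxodromic elements $s_1,s_2,s_3$ with six distinct fixed points. There is $c_0$ such that, for all large $j$, the six elements $s_i^{\pm j}$ have pairwise Gromov products at most $c_0$ at the identity. Put
$$c=c_0+\delta_0,\qquad c_1=c+2\delta_0,\qquad c_2=c_1+2\delta_0+1,$$
$$\epsilon_0=1+2c+2c_1+2\delta_0,\qquad D_0=2\diam M+1,$$
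$$D=\max\{3c_1+c_2+D_0,\ \varrho(\epsilon_0)\}.$$
Fix a large $j$ such that each $f\in\cF:=\{s_1^j,s_2^j,s_3^j\}$ has $\hd(1,f)\ge2D$. By \eqref{eq:hyp}, an element of $\Gamma$ has Gromov product greater than $c$ with at most one of the six elements $s_i^{\pm j}$. So for all $g,g'\in\Gamma$ there is $f\in\cF$ with
\begin{equation}\label{eq:choice}
(g^{-1}|f)_1\le c\qquad\text{and}\qquad(f^{-1}|g')_1\le c.
\end{equation}

A \emph{chain} is a sequence $u_0,\dots,u_n$ in $\Gamma$ with $\hd(u_j,u_{j+1})\ge D$ for $0\le j<n$ and $(u_{j-1}|u_{j+1})_{u_j}\le c$ for $0<j<n$. Its \emph{height function} is $\theta(z)=(z|u_n)_{u_0}$, which is $1$-Lipschitz for $\hd$. The next lemma is standard hyperbolic geometry.

\begin{lema}\label{le:chain}
Every chain has the following properties.
\begin{enumerate}
\item $(u_i|u_k)_{u_j}\le c_1$ for $i\le j\le k$.
\item $\theta(u_{j+1})\ge\theta(u_j)+c_2+D_0$. In particular, $\hd(u_i,u_j)\ge|j-i|$.
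\item If $\theta(z)+c_2\le\theta(u_j)\le\theta(z')-c_2$, then $\hd(z,u_j)\le\hd(z,z')+c_2$.
\end{enumerate}
\end{lema}

\begin{proof}
If $(u_i|u_j)_{u_{j-1}}\le c+\delta_0$, then $(u_i|u_{j-1})_{u_j}\ge D-c-\delta_0>c_1$, and \eqref{eq:hyp} gives $(u_i|u_{j+1})_{u_j}\le c+\delta_0$. By induction, $(u_i|u_{j-1})_{u_j}>c_1$ for all $i<j$. By symmetry, $(u_k|u_{j+1})_{u_j}>c_1$ for all $k>j$. Applying \eqref{eq:hyp} twice to $u_{j-1},u_i,u_k,u_{j+1}$, with base point $u_j$, proves (1).

We have $\theta(u_j)=\hd(u_0,u_j)-(u_0|u_n)_{u_j}$, and (1) gives $\hd(u_0,u_{j+1})\ge\hd(u_0,u_j)+D-2c_1$. So $\theta(u_{j+1})-\theta(u_j)\ge D-3c_1$, which proves (2).

For (3), note that $(z|u_0)_{u_j}-(z|u_n)_{u_j}=\theta(u_j)-\theta(z)$. Thus $(z|u_0)_{u_j}\ge c_2$, and likewise $(z'|u_n)_{u_j}\ge c_2$. Since $(u_0|u_n)_{u_j}\le c_1$, applying \eqref{eq:hyp} twice gives $(z|z')_{u_j}<c_2$. Finally, $\hd(z,u_j)\le(z|z')_{u_j}+\hd(z,z')$.
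\end{proof}

Let $z,z'\in\Gamma$, let $\gamma$ be the unit speed geodesic from $zo$ to $z'o$, and let $r=\lceil d(z,z')\rceil$. A \emph{trace} from $z$ to $z'$ is a sequence $z=z_0,z_1,\dots,z_r=z'$ with $d(z_to,\gamma(t))\le\diam M$ for $0<t<r$. It satisfies
$$d(z_t,z_{t+1})\le D_0\qquad\text{and}\qquad|t'-t|\le d(z_t,z_{t'})+D_0.$$

\begin{lema}\label{le:bottleneck}
For all $l,K\ge1$ there is $N$ with the following property. Let $u_0,\dots,u_n$ be a chain with $d(u_j,u_{j+1})\le l$ for all $j$, and let $0\le a<b\le n$. Let $z_0,\dots,z_r$ be a trace with $\theta(z_0)\le\theta(u_a)$ and $\theta(z_r)\ge\theta(u_b)$. For $a\le j\le b$ let $t_j$ be the first $t$ with $\theta(z_t)\ge\theta(u_j)$. If
$$b-a\ge N\qquad\text{and}\qquad t_b-t_a\le K(b-a),$$
then $d(z_{t_j},u_j)\le N$ for some $j$ with $a<j<b$.
\end{lema}

\begin{proof}
We have $\theta(u_j)\le\theta(z_{t_j})\le\theta(u_j)+D_0$. So for $a<j<b$, Lemma~\ref{le:chain}(3) applies to $z_{t_{j-1}}$ and $z_{t_{j+1}}$, and it gives
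$$\hd(z_{t_j},u_j)\le2D_0(t_{j+1}-t_{j-1})+c_2.$$
Put $\epsilon=40KD_0+c_2$ and fix a positive integer $q\ge\varrho(2\epsilon)$. The numbers $t_{j+1}-t_{j-1}$ add up to at most $2K(b-a)$, so at most $(b-a)/10$ of them exceed $20K$. In the same way, at most $(b-a)/10$ of the numbers $t_{j+q}-t_j$ exceed $10qK$. Hence, if $b-a\ge2(q+1)$, there is $j$ with $a<j<j+q<b$ and
$$\hd(z_{t_j},u_j)\le\epsilon,\qquad\hd(z_{t_{j+q}},u_{j+q})\le\epsilon,\qquad t_{j+q}-t_j\le10qK.$$

Put $x=u_j^{-1}z_{t_j}$, $s=z_{t_j}^{-1}z_{t_{j+q}}$ and $e=u_j^{-1}u_{j+q}$. Then $|s|\le10qKD_0$ and $|e|\le ql$, so there are finitely many possible pairs $(s,e)$. Moreover $\hd(1,e)\ge q$, and
$$\hd(x,1)\le\epsilon,\qquad\hd(xs,e)\le\epsilon.$$
If $x$ and $x'$ satisfy these two inequalities for the same pair $(s,e)$, then $x'x^{-1}$ moves both $y_0$ and $ey_0$ by at most $2\epsilon$. By acylindricity, $x$ lies in a finite set that depends only on $l$ and $K$. It suffices to take $N\ge2(q+1)$ larger than $|x|$ for all $x$ in this set.
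\end{proof}

Given $E\subset\Gamma$ and $\omega\in E^\Z$, define $g_n=g_n(\omega)$ for $n\in\Z$ by $g_0=1$ and $g_{n+1}=g_n\omega_n$.

\begin{lema}\label{le:alphabet}
Let $0\le a<h_{top}(\phi_1)$. There are a finite set $E\subset\Gamma$ and $R>0$ such that:
\begin{enumerate}
\item distinct words in $E$ of the same length have distinct products;
\item for $\omega\in E^\Z$ and $i\le j\le k$, the point $g_jo$ is within distance $R$ of $[g_io,g_ko]$;
\item $\log\#E>a\max_{w\in E}|w|$;
\item $|w|\ge8R+3$ for all $w\in E$.
\end{enumerate}
\end{lema}

\begin{proof}
Let $N_T=\#\{g:|g|\le T\}$ and $l_0=\max_{f\in\cF}|f|$. If $\hd(1,g)<D$ and $f\in\cF$, then $\hd(1,gf)\ge D$. So at least $N_T/2$ elements satisfy $|g|\le T+l_0$ and $\hd(1,g)\ge D$. We thin out this set three times.

First we keep at least a third of it, so that \eqref{eq:choice} holds with $g'=g$ and with one and the same $f$. Next we keep a proportion at least $1/(T+l_0+1)$, so that the numbers $\hd(1,g)$ lie in an interval of length one. Finally, let $P$ be the set of elements that move both $y_0$ and $fy_0$ by at most $\epsilon_0$. It is symmetric and has at most $N_0(\epsilon_0)$ elements. We keep a proportion at least $1/\#P$, so that $g^{-1}g'\notin P$ for $g\ne g'$. Call $G$ the resulting set and put $E=Gf$. By \eqref{eq:FM}, (3) holds if $T$ is large. We fix such a $T$.

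For $x_1,\dots,x_n\in G$, the sequence
\begin{equation}\label{eq:alternating}
1,\quad x_1,\quad x_1f,\quad x_1fx_2,\quad\dots,\quad z=x_1f\cdots x_nf
\end{equation}
is a chain. Suppose that also $z=x_1'f\cdots x_n'f$ with $x_i'\in G$. Let $(y,y')$ be either $(x_1,x_1')$ or $(x_1f,x_1'f)$. In both cases $|\hd(1,y)-\hd(1,y')|\le1+2c$. By Lemma~\ref{le:chain}(1) we have $(y|z)_1\ge\hd(1,y)-c_1$, and likewise for $y'$. So \eqref{eq:hyp} gives $\hd(y,y')\le\epsilon_0$. This means that $x_1^{-1}x_1'\in P$, hence $x_1=x_1'$. Now (1) follows by induction.

For (2), let $u_0,\dots,u_n$ be a chain of the form \eqref{eq:alternating}. Its steps have $d$-length at most $l=T+l_0$. Take $N$ from Lemma~\ref{le:bottleneck} with $K=l+1$, and a trace from $u_0$ to $u_n$. Call $j$ \emph{good} if $j=n$ or $d(z_{t_j},u_j)\le N$. The index $0$ is good. If $i<k$ are consecutive good indices, then
$$t_k-t_i\le l(k-i)+2N+D_0.$$
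(For $k=n$ we use $t_n\le r$ and $z_r=u_n$.) If $k-i\ge2N+D_0$, Lemma~\ref{le:bottleneck} would give a good index between them. So every $u_jo$ is within $R=l(2N+D_0)+N+D_0$ of $[u_0o,u_no]$, which proves (2).

Lastly, replace $E$ by the set of products of $q$ of its elements, with $q\ge8R+3$. This preserves (1), (2) and (3) with the same $R$. It gives (4) by Lemma~\ref{le:chain}(2).
\end{proof}

\subsection{A semiconjugacy onto a full shift}

Fix $a$, $E$ and $R$ as in Lemma~\ref{le:alphabet}. Let $v\in SX$ and let $x\in X$ be within distance $R$ of $\gamma_v(\R)$. We define the time at which $\gamma_v$ passes $x$ by
$$\tau(v,x)=\frac{\int t\,\chi(t)\,dt}{\int\chi(t)\,dt},\qquad\chi(t)=\max\{R+1-d(x,\gamma_v(t)),\,0\}.$$
This function is continuous and $\Gamma$-invariant, and $\tau(\phi_sv,x)=\tau(v,x)-s$. Since $\gamma_v$ is minimizing, $\tau(v,x)$ is within $2R+1$ of any $t$ with $d(x,\gamma_v(t))\le R$. In particular $\gamma_v(\tau(v,x))$ is within $R':=3R+1$ of $x$.

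Let $\Omega$ be the set of pairs $(\omega,v)\in E^\Z\times SX$ such that every $g_no$ is within distance $R$ of $\gamma_v(\R)$, and the times $\tau_n=\tau(v,g_no)$ satisfy
$$\tau_0=0\qquad\text{and}\qquad\tau_{n+1}\ge\tau_n+1\quad\text{for all }n\in\Z.$$
This set is compact. With $\sigma$ the shift, the map
$$F(\omega,v)=(\sigma\omega,\ \omega_0^{-1}\phi_{\tau_1}v)$$
is a homeomorphism of $\Omega$. For $n\ge1$ we have
\begin{equation}\label{eq:times}
\tau_n=\sum_{j=0}^{n-1}\tau_1\circ F^j\qquad\text{and}\qquad\big|\tau_n-|g_n|\big|\le2R'.
\end{equation}
The projection $\pi(\omega,v)=\omega$ satisfies $\pi\circ F=\sigma\circ\pi$.

\begin{lema}\label{le:H1}
The map $\pi:\Omega\to E^\Z$ is onto, and $h_{top}(F,\pi^{-1}(\omega))=0$ for every $\omega$.
\end{lema}

\begin{proof}
Given $\omega$, the segment $[g_{-n}o,g_no]$ passes within $R$ of each $g_jo$ with $|j|\le n$, say at time $t_j$. By Lemma~\ref{le:alphabet}(2) and (4),
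$$t_{j+1}-t_j\ge d(g_{-n},g_{j+1})-d(g_{-n},g_j)-2R\ge|\omega_j|-4R\ge4R+3.$$
So its times $\tau_j$ increase by at least one at each step. Parametrize it so that $\tau_0=0$. Any accumulation point $v$ of the initial vectors, as $n\to\infty$, satisfies $(\omega,v)\in\Omega$.

If $(\omega,v)$ and $(\omega,w)$ belong to $\Omega$, their times $\tau_n$, $n\ge0$, differ by at most $4R'$, by \eqref{eq:times}. The gaps $\tau_{n+1}-\tau_n$ are bounded by a constant $C$. Hence $w\in[v]_{6R'+2C}$.

The function $\tau(\cdot,o)$ is uniformly continuous on compact subsets of its domain. So for each $\epsilon>0$ there is $\epsilon'>0$ with the following property: if $\dist(\phi_iv,\phi_iw)\le\epsilon'$ for all integers $0\le i\le Cn$, then $F^j(\omega,v)$ and $F^j(\omega,w)$ are $\epsilon$-close for $0\le j\le n$. Therefore
$$h_{top}(F,\pi^{-1}(\omega))\le C\,h_{top}(\phi_1,[v]_{6R'+2C}),$$
which is zero by Theorem~\ref{teo:classes}.
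\end{proof}

Let $p$ be a probability vector on $E$, $H(p)$ its entropy, and $\beta_p$ the corresponding Bernoulli measure. Since $\pi$ is onto, $\beta_p$ has an $F$-invariant lift. Passing to an ergodic component, we get an ergodic lift $\lambda$. Put $\ell(p)=\int\tau_1\,d\lambda$. By \eqref{eq:times},
$$\Big|\ell(p)-\frac1n\int|g_n|\,d\beta_p\Big|\le\frac{2R'}n\qquad\text{for all }n\ge1.$$
So $\ell(p)$ does not depend on the lift, it is continuous in $p$, and $1\le\ell(p)\le\max_{w\in E}|w|$.

Consider the suspension flow over $F$ with roof $\tau_1$, and its ergodic probability $\hat\lambda=(\lambda\times ds)/\ell(p)$. The map that sends $(\omega,v,s)$ to the projection of $\phi_sv$ to $SM$ intertwines this flow with the geodesic flow. It carries $\hat\lambda$ to an ergodic invariant probability $\nu_p$.

\begin{lema}\label{le:value}
We have $h_{\nu_p}(\phi_1)=H(p)/\ell(p)$.
\end{lema}

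\begin{proof}
Lemma~\ref{le:H1} and \eqref{eq:LW} give $h_\lambda(F)=H(p)$. By Abramov's formula \cite{Ab}, the suspension has entropy $H(p)/\ell(p)$. This bounds the entropy of its factor $\nu_p$ from above.

For the converse, we regard all quantities as random variables under $\hat\lambda$. Let $T$ be a large integer and $n=\lfloor T/\ell(p)\rfloor$. Define $x\in\Gamma$ by $\gamma_v(s)\in x\cD$. It takes finitely many values, and $\gamma_v(s+T)\in x\kappa_T\cD$. So $y=g_n^{-1}x\kappa_T$ satisfies $|y|\le|T-\tau_n|+O(1)$. By the $L^1$ ergodic theorem, $\int|y|\,d\hat\lambda=o(T)$. Choose $C$ with $\sum_{g\in\Gamma}e^{-C|g|}<\infty$. Jensen's inequality gives
$$H(y)\le C\int|y|\,d\hat\lambda+\log\sum_{g\in\Gamma}e^{-C|g|}=o(T).$$
Since $g_n=x\kappa_Ty^{-1}$, we get $H(\kappa_T)\ge H(g_n)-o(T)$.

By Lemma~\ref{le:alphabet}(1), $H(g_n)=H(\omega_0,\dots,\omega_{n-1})$. The law of $\omega$ has a density with respect to $\beta_p$ that is bounded away from zero and infinity. So, by the law of large numbers,
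$$H(g_n)=-\int\sum_{j<n}\log p(\omega_j)\,d\hat\lambda+O(1)=nH(p)+o(n).$$
Now \eqref{eq:formula} gives $h_{\nu_p}(\phi_1)\ge H(p)/\ell(p)$.
\end{proof}

We can now conclude. The function $p\mapsto H(p)/\ell(p)$ is continuous on the simplex. It vanishes at the vertices, and it exceeds $a$ at the barycenter by Lemma~\ref{le:alphabet}(3). So it takes the value $a$, and this settles every $a<h_{top}(\phi_1)$. For the last value, entropy expansiveness makes $\nu\mapsto h_\nu(\phi_1)$ upper semicontinuous \cite{Mi}. So the flow has a measure of maximal entropy, and almost all its ergodic components have maximal entropy too. This proves Theorem~\ref{teo:katok}.

\section{Proof of Theorem~\ref{teo:transitive}}\label{sec:proof3}

We keep the notation of Section~\ref{sec:chains}. The first step is to concatenate two arbitrary elements with a sublinear loss of length.

\begin{lema}\label{le:gluing}
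Let $\delta>0$. For all large $T$ and all $g,g'\in\Gamma$ with $|g|,|g'|\le2T$, there is $k\in\Gamma$ such that
$$|k|\le\delta T\qquad\text{and}\qquad|gkg'|\ge|g|+|g'|-\delta T.$$
\end{lema}

\begin{proof}
Take $f\in\cF$ as in \eqref{eq:choice}. Put $l=\max_{f'\in\cF}|f'|$, $n=\lfloor\delta T/(2l)\rfloor$ and $k=f^n$. The sequence $1,f,\dots,f^n$ is a chain.

By Lemma~\ref{le:chain}(2), $(f|f^n)_1=\theta(f)>c+\delta_0$. Since $(g^{-1}|f)_1\le c$, inequality \eqref{eq:hyp} gives $\theta(g^{-1})\le c+\delta_0<\theta(f)$. We also have $\theta(z)=\hd(1,f^n)-(z|1)_{f^n}$, so the same argument at the other end gives $\theta(f^ng')>\theta(f^{n-1})$.

A trace from $g^{-1}$ to $f^ng'$ has at most $4T+nl+1\le K(n-2)$ steps, with $K$ independent of $T$, $g$ and $g'$. Apply Lemma~\ref{le:bottleneck} with $a=1$ and $b=n-1$. For large $T$, it shows that $[g^{-1}o,f^ng'o]$ passes within $N+D_0$ of some $f^jo$ with $0<j<n$. Therefore
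\begin{align*}
|gkg'|&\ge d(g^{-1},f^j)+d(f^j,f^ng')-2(N+D_0)\\
&\ge|g|+|g'|-nl-2(N+D_0),
\end{align*}
and the lemma follows.
\end{proof}

Let $\mathcal U_1,\mathcal U_2\subset SM$ be nonempty open sets. Choose nonempty open sets $\mathcal U_i'\subset\mathcal U_i$ and $\alpha\in(0,\pi)$ such that a unit vector lies in $\mathcal U_i$ whenever it makes an angle less than $\alpha$ with a vector of $\mathcal U_i'$ at the same footpoint. The Liouville measure is invariant and has full support. So by Birkhoff's theorem there are $v_1,v_2\in SM$ and $\rho>0$ such that, for all large $T$, the sets
$$A_1=\{t\in[0,T/2]:\phi_tv_1\in\mathcal U_1'\},\qquad A_2=\{s\in[T/2,T]:\phi_sv_2\in\mathcal U_2'\}$$
have measure at least $\rho T$. Fix $\delta\in(0,1/4)$ with $4\delta<\rho^2(1-\cos\alpha)$.

For large $T$, apply Lemma~\ref{le:gluing} to $g=\kappa_T(v_1)$ and $g'=\kappa_T(v_2)$, whose lengths are $T+O(1)$. Let $\gamma_1=\gamma_{\tilde v_1}$, $\gamma_2=gk\gamma_{\tilde v_2}$, and
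$$\Delta(t,s)=d(\gamma_1(t),\gamma_2(s)).$$
Then $\Delta(T,0)\le2\delta T$ and $\Delta(0,T)\ge2T-2\delta T$. By the triangle inequality,
\begin{equation}\label{eq:defect}
|\Delta(t,s)-(T-t+s)|\le2\delta T\qquad\text{for all }t,s\in[0,T].
\end{equation}

On the square $\Pi=[0,T/2]\times[T/2,T]$ we have $\Delta\ge T/2$, so $\Delta$ is smooth there. Consider the geodesic from $\gamma_1(t)$ to $\gamma_2(s)$. Let $\alpha_1(t,s)$ be the angle between its initial vector and $\dot\gamma_1(t)$, and $\alpha_2(t,s)$ the angle between its final vector and $\dot\gamma_2(s)$. The first variation formula gives $\partial_t\Delta=-\cos\alpha_1$ and $\partial_s\Delta=\cos\alpha_2$. By \eqref{eq:defect},
$$\int_0^{T/2}(1-\cos\alpha_1)\,dt\le4\delta T\qquad\text{and}\qquad\int_{T/2}^T(1-\cos\alpha_2)\,ds\le4\delta T.$$
Hence
$$\iint_\Pi(2-\cos\alpha_1-\cos\alpha_2)\,dt\,ds\le4\delta T^2<(\rho T)^2(1-\cos\alpha).$$
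So both angles are less than $\alpha$ at some $(t,s)\in A_1\times A_2$. The corresponding geodesic projects to an orbit that goes from $\mathcal U_1$ to $\mathcal U_2$. As these open sets were arbitrary, Baire's theorem gives a dense orbit. This proves Theorem~\ref{teo:transitive}.

\section{Examples}\label{sec:example}

Theorem~\ref{teo:classes} needs no hypothesis on the group. We list some situations covered by the other two theorems, and then return to measures of maximal entropy.

\subsection*{Example 1: Hyperbolic fundamental groups}
Suppose that $\Gamma$ is Gromov hyperbolic, as happens when $M$ also admits a metric of negative curvature. Its action on a Cayley graph is acylindrical. It is not virtually cyclic, because $M$ is closed and aspherical with $m\ge2$. So every metric without conjugate points on $M$ has a transitive geodesic flow with ergodic measures of all entropies, whether or not its geodesic rays diverge.

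\subsection*{Example 2: Three-manifolds}
Let $M$ be orientable of dimension three. It is irreducible, since $X$ is diffeomorphic to $\R^3$. By Minasyan and Osin \cite{MO}, $\Gamma$ is acylindrically hyperbolic unless it is virtually polycyclic or $M$ is Seifert fibered. Outside these two cases, Theorems~\ref{teo:katok} and~\ref{teo:transitive} apply. This includes manifolds with incompressible tori, where visibility fails. According to \cite{OA}, some closed three-manifolds without conjugate points admit no metric of nonpositive curvature.

\subsection*{Example 3: Nonpositively curved background metrics}
If $M$ admits a rank one metric of nonpositive curvature, then $\Gamma$ is acylindrically hyperbolic (see \cite[Section 8]{Os}). So the transitivity in \cite{Ba} extends to all metrics without conjugate points on $M$. Flat tori and Riemannian products have nonconstant first integrals, so the hypothesis of Theorem~\ref{teo:transitive} cannot be dropped.

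\subsection*{Expansive factors}
When $X$ is a visibility manifold, Mamani and Ruggiero \cite{MR} construct a time-preserving semiconjugacy from the geodesic flow onto an expansive flow. Its fibers come from bi-asymptotic geodesics, so the following corollary applies to it.

\begin{cor}\label{cor:factor}
Let $\pi$ be a time-preserving semiconjugacy from the geodesic flow onto a continuous flow $\psi$ on a compact metric space. Assume that each fiber lies in the projection of some class $[v]_R$. Then $\pi$ preserves the entropy of every invariant measure, and the measures of maximal entropy of $\phi$ are exactly the invariant lifts of those of $\psi$. If $\psi$ has only one such measure $\mu$, and $\mu$-almost every fiber is a point, then $\phi$ has only one as well.
\end{cor}

\begin{proof}
The first claim follows from Theorem~\ref{teo:classes} and \eqref{eq:LW}. It implies the second, because every $\psi$-invariant probability has an invariant lift. Finally, a measure for which almost every fiber is a point has a single lift.
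\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} L. M. Abramov, \emph{On the entropy of a flow}, Dokl. Akad. Nauk SSSR 128 (1959), 873--875.

\bibitem{Ba} W. Ballmann, \emph{Axial isometries of manifolds of non-positive curvature}, Math. Ann. 259 (1982), 131--144.

\bibitem{Bo} R. Bowen, \emph{Entropy-expansive maps}, Trans. Amer. Math. Soc. 164 (1972), 323--331.

\bibitem{BI} D. Burago and S. Ivanov, \emph{Riemannian tori without conjugate points are flat}, Geom. Funct. Anal. 4 (1994), 259--269.

\bibitem{Bu} K. Burns, \emph{The flat strip theorem fails for surfaces with no conjugate points}, Proc. Amer. Math. Soc. 115 (1992), 199--206.

\bibitem{Buz} J. Buzzi, \emph{Intrinsic ergodicity of smooth interval maps}, Israel J. Math. 100 (1997), 125--161.

\bibitem{BFSV} J. Buzzi, T. Fisher, M. Sambarino and C. V\'asquez, \emph{Maximal entropy measures for certain partially hyperbolic, derived from Anosov systems}, Ergodic Theory Dynam. Systems 32 (2012), 63--79.

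\bibitem{CKW} V. Climenhaga, G. Knieper and K. War, \emph{Uniqueness of the measure of maximal entropy for geodesic flows on certain manifolds without conjugate points}, Adv. Math. 376 (2021); arXiv:1903.09831.

\bibitem{DS} T. Downarowicz and J. Serafin, \emph{Fiber entropy and conditional variational principles in compact non-metrizable spaces}, Fund. Math. 172 (2002), 217--247.

\bibitem{Eb} P. Eberlein, \emph{Geodesic flow in certain manifolds without conjugate points}, Trans. Amer. Math. Soc. 167 (1972), 151--170.

\bibitem{FM} A. Freire and R. Ma\~n\'e, \emph{On the entropy of the geodesic flow in manifolds without conjugate points}, Invent. Math. 69 (1982), 375--392.

\bibitem{GR} K. Gelfert and R. Ruggiero, \emph{Geodesic flows modeled by expansive flows}, Proc. Edinb. Math. Soc. 62 (2019); arXiv:1703.07455.

\bibitem{GKOS} E. Glasmachers, G. Knieper, C. Ogouyandjou and J. P. Schr\"oder, \emph{Topological entropy of minimal geodesics and volume growth on surfaces}, J. Mod. Dyn. 8 (2014), 75--91.

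\bibitem{Gr} L. W. Green, \emph{A theorem of E. Hopf}, Michigan Math. J. 5 (1958), 31--34.

\bibitem{GSW} L. Guan, P. Sun and W. Wu, \emph{Measures of intermediate entropies and homogeneous dynamics}, Nonlinearity 30 (2017), 3349--3361.

\bibitem{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. Inst. Hautes \'Etudes Sci. 51 (1980), 137--173.

\bibitem{Kn98} G. Knieper, \emph{The uniqueness of the measure of maximal entropy for geodesic flows on rank 1 manifolds}, Ann. of Math. 148 (1998), 291--314.

\bibitem{Kn25} G. Knieper, \emph{Uniqueness of the measure of maximal entropy for geodesic flows on coarse hyperbolic manifolds without conjugate points}, arXiv:2511.03672.

\bibitem{LW} F. Ledrappier and P. Walters, \emph{A relativised variational principle for continuous transformations}, J. London Math. Soc. 16 (1977), 568--576.

\bibitem{LiuW} F. Liu and F. Wang, \emph{Entropy-expansiveness of geodesic flows on closed manifolds without conjugate points}, Acta Math. Sin. (Engl. Ser.) 32 (2016), 507--520.

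\bibitem{MR} E. F. Mamani and R. Ruggiero, \emph{Expansive factors for geodesic flows of compact manifolds without conjugate points and with visibility universal covering}, arXiv:2311.02698.

\bibitem{MO} A. Minasyan and D. Osin, \emph{Acylindrical hyperbolicity of groups acting on trees}, Math. Ann. 362 (2015), 1055--1105.

\bibitem{Mi} M. Misiurewicz, \emph{Topological conditional entropy}, Studia Math. 55 (1976), 175--200.

\bibitem{OA} OpenAI, \emph{A three-manifold without conjugate points and without a nonpositively curved metric}, preprint (2026), github.com/openai/math.

\bibitem{Os} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016), 851--888.

\bibitem{SV} M. Sambarino and C. H. V\'asquez, \emph{Bowen measure for derived from Anosov diffeomorphisms}, arXiv preprint (April 2009).

\bibitem{Si} A. Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. 283 (2016), 649--658.

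\bibitem{Sun} P. Sun, \emph{Ergodic measures of intermediate entropies for dynamical systems with approximate product property}, arXiv:1906.09862.

\bibitem{Ya} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. IMRN (2019), 7259--7323.

\end{thebibliography}
\end{document}
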